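\documentclass[oneside,12pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbf{C}}
\renewcommand{\O}{\mathscr{O}}
\newcommand{\shE}{\mathscr{E}}
\newcommand{\shL}{\mathscr{L}}
\newcommand{\shM}{\mathscr{M}}
\newcommand{\shN}{\mathscr{N}}
\newcommand{\shP}{\mathscr{P}}
\newcommand{\shR}{\mathscr{R}}
\newcommand{\shU}{\mathscr{U}}
\newcommand{\foA}{\mathfrak{A}}
\newcommand{\foF}{\mathfrak{F}}
\newcommand{\foG}{\mathfrak{G}}
\newcommand{\foH}{\mathfrak{H}}
\newcommand{\foY}{\mathfrak{Y}}
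\newcommand{\foZ}{\mathfrak{Z}}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}

\begin{document}

\title[Formal liftings and decomposition]
{Formal liftings and the weak Beauville--Bogomolov decomposition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14J32, 14G22, 14D15, 14L15}

\begin{abstract}
Let $V$ be the rigid-analytic generic fiber of a formal lifting to characteristic zero
of a smooth projective $n$-fold $Y$ in characteristic $p>0$.
We show that the Albanese map of $V$ is smooth and locally trivial whenever $\omega_Y$ is anti-nef.
If $c_1=0$ and $p>2n+1$, a finite \'etale covering of $V$ is the product of an abeloid variety
and a variety all of whose finite \'etale coverings have irregularity zero.
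The lifting may be ramified and need not be algebraizable.
The proofs use anti-affine groups, equivariant deformation theory and the Hodge--Tate filtration.
\end{abstract}

\maketitle
\tableofcontents

%===========================================================
\section*{Introduction}

The Beauville--Bogomolov Decomposition of a compact K\"ahler manifold with $c_1=0$
(\cite{Bogomolov}, \cite{Beauville}) has two parts.
The first, often called the \emph{weak decomposition}, splits a finite \'etale covering into
a torus and a manifold on which no further covering produces holomorphic one-forms.
The second splits the latter manifold into hyperk\"ahler and Calabi--Yau factors.
The first part concerns the Albanese map, and Cao \cite{Cao} found its counterpart
for projective manifolds with anti-nef dualizing sheaf: their Albanese maps are locally trivial.

In characteristic $p>0$, Patakfalvi and Zdanowicz \cite{PZ} established a weak decomposition
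for Frobenius split varieties. Following work of Ejiri and Patakfalvi \cite{EP},
Fan and Zhang \cite{FZ} recently showed that the Albanese map of any smooth projective variety $Y$
with $\omega_Y$ anti-nef becomes locally trivial after an isogeny.
Here the isogeny may be inseparable and the fibers non-reduced.
This happens for the \emph{Moret-Bailly families} of R\"ossler and Schr\"oer \cite{RS},
who compared the non-reduced fibers with Cao's theorem to exclude projective liftings to characteristic zero.

Deformation theory, however, produces \emph{formal} liftings, as in the unobstructedness theorem
of Brantner and Taelman \cite{BT}. Their generic fibers are smooth proper rigid spaces,
and usually are not algebraic if $H^2(Y,\O_Y)\neq 0$. None of the above results in characteristic zero applies to them.
There is no Ricci-flat metric, and even Hodge symmetry can fail for generic fibers of formal liftings \cite{Petrov}.
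Accordingly, \cite{RS} excludes only those formal liftings on which an ample sheaf can be constructed,
and leaves the general case as a conjecture.

The aim of this paper is to prove Cao's theorem and the weak decomposition for arbitrary formal liftings.
Throughout, $R$ is a complete discrete valuation ring with algebraically closed residue field $k$ of characteristic $p>0$,
uniformizer $\pi$, and field of fractions $K$ of characteristic zero.
We write $\CC$ for a completed algebraic closure of $K$.
Let $Y$ be a smooth connected projective $k$-scheme of dimension $n$.
A \emph{formal lifting} is a proper flat formal scheme $\foY\ra\Spf(R)$ with closed fiber $Y$,
and $V=\foY_K$ denotes its rigid generic fiber. The condition $c_1=0$ means that $\omega_Y$ is numerically trivial.
The role of complex tori is played by \emph{abeloid varieties}, that is, smooth proper connected rigid groups.
Our first result is:

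\begin{maintheorem}
{\rm (See Thm.\ \ref{albanese} and Cor.\ \ref{isogeny}.)}
Suppose that $\omega_Y$ is anti-nef. After a finite extension of $K$, the Albanese map $\alpha:V\ra A$
is smooth and surjective, and there is a smooth surjective homomorphism of rigid groups $H\ra A$ with
$$
V\times_AH\simeq H\times\alpha^{-1}(0)
$$
over $H$. If $c_1=0$, one may choose $H\ra A$ to be an isogeny of abeloid varieties.
\end{maintheorem}

Thus the singularities of the Albanese fibers of $Y$ disappear in every lifting.
The idea is to lift symmetries rather than invertible sheaves.
The work of Fan and Zhang yields a semi-abelian variety that acts on $Y$ and is transitive on the Albanese variety.
It has only constant global functions, so it acts trivially on $H^1(Y,\Theta_Y)$.
This forces its torsion points of order prime to $p$ to extend to every deformation,
and their density gives a rigid group of the required size acting on $V$.

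Over the complex numbers, the weak decomposition follows by applying such a statement to all finite \'etale coverings.
This is impossible here, because a covering of $V$ may be wildly ramified along $Y$.
The second result overcomes this difficulty. By a \emph{covering} we always mean a finite \'etale surjection with
geometrically connected source, defined over some finite extension of $K$.

\begin{maintheorem}
{\rm (See Thm.\ \ref{decomposition}.)}
Suppose that $c_1=0$ and $p>2n+1$. Then there is a covering
$$
B\times Z\lra V,
$$
where $B$ is an abeloid variety, and $Z$ is a smooth proper rigid space with $\omega_Z\simeq\O_Z$
such that $H^1(Z',\O_{Z'})=0$ for every covering $Z'\ra Z$.
\end{maintheorem}

There is no assumption on the Frobenius, on the Hodge--de Rham spectral sequence of $Y$, or on the ramification of $R$.
For the proof we bound the irregularity of all coverings by $n$.
This follows the classical route of Ueno \cite{Ueno}, Fujita \cite{Fujita} and Kawamata \cite{Kawamata},
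with the Hodge--Tate filtration replacing the Hodge metric.
The bound leaves no room for wild inertia to act on the first cohomology.

We do not obtain the second part of the decomposition in general.
If $H^2(Z,\O_Z)=0$, then $Z$ is projective and the classical theorem applies to it.
This gives the full decomposition when $\dim(Z)\leq 3$ (Corollary \ref{full}).
It remains open whether a non-algebraic $Z$ of higher dimension splits into hyperk\"ahler and Calabi--Yau factors,
and whether the bound on $p$ is needed.

The text proceeds as follows.
Section \ref{Closed fiber} produces automorphisms of $Y$, and Section \ref{Lifting} extends them to $\foY$.
Theorem A is proved in Section \ref{Albanese map}.
Section \ref{Abeloid} supplies the bound on the irregularity, which leads to Theorem B in Section \ref{Wild}.
In Section \ref{Non-existence} we derive an obstruction against formal liftings and apply it to Moret-Bailly families.

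%===========================================================
\section{Automorphisms of the closed fiber}
\label{Closed fiber}

In this section we work over $k$. Write $f:Y\ra\Alb_Y$ for the Albanese map.
By the Rigidity Lemma (\cite{GIT}, Proposition 6.1) there is a homomorphism
$$
\rho_Y:\Aut^0_Y\lra\Alb_Y\quad\text{with}\quad f(gy)=f(y)+\rho_Y(g).
$$
We call $Y$ \emph{Albanese-homogeneous} if $\rho_Y$ is surjective.
To verify this property for anti-nef $\omega_Y$, we use three known results:
\begin{enumerate}
\item[(a)] If $\omega_Y$ is anti-nef, then $f$ is surjective (\cite{EP}, Theorem 1.3).
\item[(b)] If $\omega_Y$ is anti-nef, there is an $f$-ample invertible sheaf $\shL$ such that the sheaves
$f_*(\shL^{\otimes m})$, $m\geq 0$ are locally free and numerically flat (\cite{FZ}, Theorem 4.1).
\item[(c)] A numerically flat locally free sheaf on an abelian variety $A$ has the form $\bigoplus\shU_\shP\otimes\shP$,
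with $\shP\in\Pic^0(A)$ and $\shU_\shP$ unipotent, that is, an iterated extension of copies of $\O_A$
(Langer, Miyanishi and Mukai; see \cite{FZ}, Theorem 3.2).
\end{enumerate}

\begin{lemma}
\label{translation}
Let $A$ be an abelian variety and $t_a$ the translation by $a\in A(k)$.
For numerically flat locally free sheaves $\shE$ there are isomorphisms $t_a^*\shE\ra\shE$
that are natural in $\shE$ and compatible with tensor products.
\end{lemma}

\proof
There are no non-zero maps between summands in (c) that belong to different $\shP$.
So the decomposition is natural and compatible with tensor products,
and we may treat invertible and unipotent sheaves separately.

Rigidify each $\shP\in\Pic^0(A)$ at the origin. The pairs $(\shP,v)$, where $v$ is a non-zero vector in the fiber at $a$,
form a commutative extension of $\Pic^0(A)$ by $k^\times$. It splits because $k^\times$ is divisible.
Choose a splitting $\shP\mapsto v_\shP$, and take the unique isomorphism $t_a^*\shP\ra\shP$ that sends $v_\shP$ to the rigidification.

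Next choose points $a_e$ with $a_0=a$ and $pa_{e+1}=a_e$. Let $\shU$ be unipotent.
Since $[p]^*$ vanishes on $H^1(A,\O_A)$, induction on the rank shows that $[p^e]^*\shU=U\otimes_k\O_A$ for large $e$,
where $U$ is the space of global sections. The descent datum is a linear action of the group scheme $A[p^e]$ on $U$.
The identity of $U$ gives an isomorphism $t_{a_e}^*(U\otimes\O_A)\ra U\otimes\O_A$ that commutes with this action.
It descends to an isomorphism $t_a^*\shU\ra\shU$, which is independent of $e$, natural, and compatible with tensor products.
\qed

\medskip
The following is essentially contained in \cite{FZ}. We deduce it from the statements above.

\begin{proposition}
\label{homogeneous}
If $\omega_Y$ is anti-nef, then $Y$ is Albanese-homogeneous.
\end{proposition}

\proof
Set $A=\Alb_Y$ and choose $\shL$ as in (b). Then $Y$ is the relative homogeneous spectrum of $\bigoplus_m f_*(\shL^{\otimes m})$.
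By Lemma \ref{translation}, this graded algebra is isomorphic to all its translates.
So every translation of $A$ is covered by an automorphism $g$ of $Y$ with $g^*\shL\simeq\shL$.

These automorphisms form a group, and preserve the numerical class of an ample sheaf of the form $\shL\otimes f^*\shN$.
Their graphs thus have the same Hilbert polynomial, so they lie in finitely many components of $\Aut_Y$.
Hence the image of $\Aut^0_Y(k)$ has finite index in $A(k)$. The latter group is divisible, so the index is one.
\qed

\begin{proposition}
\label{semi-abelian}
Suppose that $Y$ is Albanese-homogeneous. Then there is a semi-abelian variety $S\subset\Aut_Y^0$
that maps onto $\Alb_Y$ and acts trivially on $H^1(Y,\Theta_Y)$. If moreover $c_1=0$, the homomorphism $\rho_Y$ is finite.
\end{proposition}

\proof
Let $G$ be the reduction of $\Aut^0_Y$, and $S\subset G$ the smallest normal subgroup scheme with affine quotient.
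It is \emph{anti-affine}, which means $h^0(\O_S)=1$. In positive characteristic, anti-affine groups are semi-abelian varieties
(\cite{Brion}, Proposition 2.2). The abelian variety $\Alb_Y/\rho_Y(S)$ is a quotient of the affine group $G/S$, hence is trivial.
The representation of $S$ on $H^1(Y,\Theta_Y)$ is a morphism from $S$ to an affine scheme, hence is constant.

By the theorem of Nishi and Matsumura \cite{Matsumura}, the kernel of $G\ra\Alb_Y$ is affine.
If it has positive dimension, then $Y$ is birationally ruled, again by \cite{Matsumura}.
In that case $\omega_Y$ has negative degree on a general ruling, so $c_1\neq0$.
\qed

%===========================================================
\section{Lifting automorphisms of finite order}
\label{Lifting}

Fix a formal lifting $\foY$, and set $R_i=R/\pi^{i+1}R$ and $Y_i=\foY\otimes_RR_i$.
The next argument belongs to Rim's equivariant deformation theory \cite{Rim}.
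It is used for the sign involution in the proof of \cite{RS}, Proposition 8.4.

\begin{proposition}
\label{tame lifts}
Let $\gamma$ be an automorphism of $Y$ of finite order $N$ prime to $p$ that acts trivially on $H^1(Y,\Theta_Y)$.
Then $\gamma$ extends to an automorphism of $\foY$.
\end{proposition}

\proof
We construct compatible extensions $\gamma_i\in\Aut(Y_i/R_i)$ with $\gamma_i^N=\id$. Suppose that $\gamma_i$ is given.
Consider the isomorphism classes of pairs $(Y',u)$, where $Y'$ is flat over $R_{i+1}$ and $u:Y_i\ra Y'\otimes R_i$ is an isomorphism.
They form a torsor under $H^1(Y,\Theta_Y)$, which is non-empty because of $Y_{i+1}$.
The automorphism $\gamma_i$ acts on the torsor by composition with $u$, compatibly with the action of $\gamma$ on $H^1(Y,\Theta_Y)$.
The latter is trivial, so $\gamma_i$ acts as the translation by some vector $t$. From $Nt=0$ we get $t=0$.

Thus $\gamma_i$ extends to an automorphism $\gamma'$ of $Y_{i+1}$.
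The automorphisms of $Y_{i+1}$ that are trivial on $Y_i$ form the vector space $H^0(Y,\Theta_Y)$, whence $\gamma'^{Np}=\id$.
Now put $\gamma_{i+1}=\gamma'^e$, with $e\equiv1$ modulo $N$ and $e\equiv0$ modulo $p$.
\qed

\medskip
Although $\foY$ may carry no ample sheaf, each $Y_i$ is projective. Indeed, the obstruction to extending an invertible sheaf
by one step is additive and lies in the $k$-vector space $H^2(Y,\O_Y)$, so it vanishes for $p$-th powers.
Consequently the group schemes $\Aut^0_{Y_i/R_i}$ exist and are of finite type.
They are compatible with base-change, and define a formal group scheme $\foG$ topologically of finite type over $R$,
which acts on $\foY$ and has closed fiber $\Aut_Y^0$.

Let $\foH\subset\foG$ be the closed formal subscheme defined by the ideal of sections annihilated by some power of $\pi$.
It is flat, and every morphism from a flat formal scheme to $\foG$ factors over it.
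In particular $\foH$ is a subgroup, and $\foH(R)=\foG(R)$.

\begin{proposition}
\label{flat part}
In the situation of Proposition \ref{semi-abelian}, the closed fiber $\foH_k$ contains $S$.
\end{proposition}

\proof
By Proposition \ref{tame lifts}, each point of $S(k)$ of finite order prime to $p$ is the reduction of a point in $\foG(R)=\foH(R)$.
Such points are Zariski dense in any semi-abelian variety. Since $S$ is reduced and $\foH_k\subset\Aut^0_Y$ is closed, the assertion follows.
\qed

%===========================================================
\section{The Albanese map of a formal lifting}
\label{Albanese map}

Let $X$ be a smooth proper geometrically connected rigid space over $K$, with a rational point.
One says that $X$ has \emph{projective reduction} if it admits a formal model with projective closed fiber.
We need the following results of Li \cite{Li} and of Hansen and Li (\cite{HL}, Theorem 1.2 and Section 4).
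For such $X$, the Picard variety $\Pic^0_X$ is an abeloid variety of dimension $q(X)=h^1(\O_X)$.
Its dual $A$ receives the Albanese map $\alpha:X\ra A$, which is universal for pointed morphisms to abeloid varieties. The map
\begin{equation}
\label{first cohomology}
\alpha^*:H^1(A_\CC,\QQ_l)\lra H^1(X_\CC,\QQ_l)
\end{equation}
is bijective for every prime $l$, including $l=p$, and both sides have dimension $2q(X)$.

This applies to $V=\foY_K$, which has a rational point by Hensel's Lemma. Write $\alpha:V\ra A$ for its Albanese map.

\begin{proposition}
\label{good reduction}
After a finite extension of $K$, the map $\alpha$ is the generic fiber of a morphism $\foY\ra\foA$ to a formal abelian scheme,
and the induced homomorphism $\Alb_Y\ra\foA_k$ is an isogeny.
\end{proposition}

\proof
Fix a prime $l\neq p$. For smooth formal schemes the nearby cycles are trivial \cite{Berkovich},
so $H^1(V_\CC,\QQ_l)=H^1(Y,\QQ_l)$, with trivial Galois action.
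By \eqref{first cohomology}, the action on the Tate module of $A$ is trivial as well.

According to L\"utkebohmert's uniformization theorem (\cite{Luetkebohmert}, Chapter 7), after a finite extension we have $A=E/M$.
Here $E$ is an extension of the generic fiber of a formal abelian scheme $\foA$ by a split torus,
and $M$ is a lattice whose rank is the dimension of the torus.
If $M\neq0$, the $l$-power roots of its elements generate extensions of unbounded ramification,
and the Galois action on the Tate module has infinite image. Hence $M=0$ and $A=\foA_K$.

A formal abelian scheme is the formal N\'eron model of its generic fiber \cite{BS}.
Since $\foY$ is smooth, $\alpha$ extends to $\foY\ra\foA$.
Using \eqref{first cohomology} and nearby cycles once more, we see that $H^1(\foA_k,\QQ_l)\ra H^1(Y,\QQ_l)$ is bijective.
So $\Alb_Y\ra\foA_k$ is an isogeny.
\qed

\begin{theorem}
\label{albanese}
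Suppose that $Y$ is Albanese-homogeneous, for example that $\omega_Y$ is anti-nef. Let $H=\foH_K$.
After a finite extension of $K$, there is a smooth surjective homomorphism $\rho:H\ra A$ with $\alpha(hv)=\alpha(v)+\rho(h)$.
The Albanese map $\alpha:V\ra A$ is smooth and surjective, and $V\times_AH\simeq H\times\alpha^{-1}(0)$ over $H$.
\end{theorem}

\proof
Extend $K$ as in Proposition \ref{good reduction}, and write $\alpha:\foY\ra\foA$ also for the formal model. Consider
$$
\foG\times\foY\lra\foA,\qquad (g,y)\longmapsto\alpha(gy)-\alpha(y).
$$
This contracts the fiber over the neutral element, and $\foG$ is connected.
The Rigidity Lemma, applied over each $R_i$, shows that the map depends only on $g$.
We obtain a morphism $\foG\ra\foA$, which is a homomorphism by its defining formula. Let $\rho:\foH\ra\foA$ be its restriction.

On closed fibers, $\rho$ is the restriction of $\rho_Y$ followed by the isogeny $\Alb_Y\ra\foA_k$.
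It is surjective by Propositions \ref{semi-abelian} and \ref{flat part}.
A surjective homomorphism of algebraic group schemes with reduced target is faithfully flat.
Since $\foH$ is flat over $R$, the fiber-wise criterion shows that $\rho:\foH\ra\foA$ is faithfully flat.
The same then holds for $H\ra A$. Its kernel is a rigid group in characteristic zero, hence smooth.
Therefore $H\ra A$ is smooth and surjective.

For each $v\in V(\CC)$, the composition of the orbit map $h\mapsto hv$ with $\alpha$ is a translate of $\rho$.
So $\alpha$ is surjective, and surjective on all tangent spaces. Being a morphism of smooth spaces, it is smooth.
Finally,
$$
H\times\alpha^{-1}(0)\lra V\times_AH,\qquad (h,z)\longmapsto(hz,h)
$$
has the inverse $(v,h)\mapsto(h,h^{-1}v)$.
\qed

\begin{corollary}
\label{isogeny}
Suppose $c_1=0$. After a finite extension of $K$, there is an isogeny of abeloid varieties $B\ra A$ with
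$V\times_AB\simeq B\times\alpha^{-1}(0)$. Moreover, $\omega_V$ has finite order.
\end{corollary}

\proof
By Proposition \ref{semi-abelian}, the map $\rho:\foH\ra\foA$ is finite on closed fibers, hence finite.
So $H\ra A$ is finite and \'etale, and the identity component $B=H^0$ has the desired property.

The group schemes $\Pic^0_{Y_i/R_i}$ define a formal group scheme topologically of finite type over $R$.
Its generic fiber is quasicompact, so has only finitely many components. Since $\omega_Y$ is numerically trivial,
some power of $\omega_{\foY/R}$ is a point of this formal group scheme. A further power thus lies in $\Pic^0_V$,
in other words $\omega_V^{\otimes m}\simeq\alpha^*\shP$ for some $m\geq1$ and $\shP\in\Pic^0(A)$.
The pullback of $\omega_V$ to $B\times\alpha^{-1}(0)$ is the dualizing sheaf, which is trivial on $B\times\{z\}$, where $z$ is the base point.
So $\shP$ becomes trivial on $B$. Taking the norm along $B\ra A$, we see that $\shP$ has finite order.
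\qed

%===========================================================
\section{Morphisms to abeloid varieties}
\label{Abeloid}

This section provides an auxiliary bound on the irregularity, for spaces that need not have a smooth formal model.
All rigid spaces are over $\CC$, and projective varieties are identified with their analytifications.
We freely use Kiehl's finiteness theorem, Stein factorization, generic smoothness for proper morphisms, and GAGA.
The starting point is a substitute for the theorem of the fixed part.

\begin{lemma}
\label{fixed part}
Let $g:X\ra T$ be a morphism from a smooth proper rigid space to a smooth connected projective curve,
smooth over a dense Zariski open $U\subset T$. Then the kernel of $H^i(X,\O_X)\ra H^i(X_t,\O_{X_t})$ does not depend on $t\in U(\CC)$.
\end{lemma}

\proof
The Hodge--Tate spectral sequence of a smooth proper rigid space degenerates (\cite{BMS}, Theorem 13.3).
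Its edge map is a natural inclusion
$$
H^i(X,\O_X)\subset H^i(X,\QQ_p)\otimes\CC,
$$
and likewise for $X_t$. It thus suffices to prove the assertion with coefficients in $\QQ_p$.
The sheaves $R^ig_*(\ZZ/p^e\ZZ)$ are locally constant on $U$, and their stalks are the cohomology groups of the fibers
(\cite{SW}, Theorem 10.5.1). Since $U$ is connected, a section that vanishes at one point vanishes everywhere.
Now pass to the limit over $e$ and invert $p$.
\qed

\begin{proposition}
\label{genus}
Let $X$ be a smooth proper connected rigid space with $\omega_X\simeq\O_X$, and $f:X\ra S$ a morphism
onto a normal projective variety with $f_*\O_X=\O_S$. Then $h^0(S_{\rm reg},\omega_S)\leq1$.
\end{proposition}

\proof
Suppose there are two independent sections, and let $d=\dim(X)-\dim(S)$.
Let $T\subset S$ be a general linear section of dimension one. It is smooth and connected, and avoids both the singular locus
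and the points whose fibers have dimension $>d$, because these loci have codimension at least two.
The ratio of our two sections is non-constant on $T$, so $\shM=\omega_S|T$ has $h^0(\shM)\geq2$.

By generic smoothness, the preimage $X'=f^{-1}(T)$ is smooth. The projection $g:X'\ra T$ is flat of relative dimension $d$,
with $g_*\O_{X'}=\O_T$. Adjunction gives
$$
\omega_{X'}\simeq g^*(\omega_T\otimes\shM^{-1}).
$$
Let $\shR$ be the quotient of $R^dg_*\O_{X'}$ by its torsion subsheaf. We claim that $\shR\simeq\shM$.
The direct images in degree $>d$ vanish. So for every invertible sheaf $\shN$ on $T$,
the Leray spectral sequence and Serre duality \cite{Beyer} yield
$$
h^1(\shR\otimes\shN)=h^{d+1}(g^*\shN)=h^0(\omega_T\otimes\shM^{-1}\otimes\shN^{-1})=h^1(\shM\otimes\shN).
$$
For $\shN$ of very negative degree, Riemann--Roch shows that $\shR$ has rank one and the same degree as $\shM$.
For $\shN=\omega_T\otimes\shM^{-1}$ we get $h^0(\shM\otimes\shR^{-1})=1$, and the claim follows.

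Since $T$ is a curve, both maps
$$
H^d(X',\O_{X'})\lra H^0(T,R^dg_*\O_{X'})\lra H^0(T,\shR)
$$
are surjective. The top direct image commutes with base-change, and the smooth fibers are connected with trivial dualizing sheaf.
So over the open set $U\subset T$ where $g$ is smooth, we have $\shR\otimes\kappa(t)=H^d(X'_t,\O_{X'_t})$.
Fix $t\in U(\CC)$. Since $h^0(\shR)\geq2$, some non-zero section of $\shR$ vanishes at $t$.
Lift it to $H^d(X',\O_{X'})$. By Lemma \ref{fixed part} the section vanishes at all points of $U$, which is absurd.
\qed

\medskip
To apply this we have to produce projective varieties. Recall that abeloid varieties have duals (\cite{Luetkebohmert}, Chapters 6 and 7).
This gives quotients up to isogeny: for an abeloid subvariety $B\subset A$, dualizing the identity component of the kernel of
$\Pic^0_A\ra\Pic^0_B$ yields a surjective homomorphism $A\ra A'$ whose kernel has identity component $B$.
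The \emph{stabilizer} of an irreducible closed analytic subset $W\subset A$ is the closed subgroup $\bigcap_{w\in W(\CC)}(W-w)$.

\begin{lemma}
\label{algebraic}
Let $W$ be an irreducible closed analytic subset of an abeloid variety $A$.
If its stabilizer is finite, then $W$ lies in a translate of a closed subgroup that is an abelian variety.
\end{lemma}

\proof
We may assume that $m=\dim(W)$ is positive. For each smooth point $w\in W$, let $j_r(w)$ be the $r$-th infinitesimal neighborhood
of the origin in $W-w$, viewed as a point in a Grassmannian of quotients of $\O_{A,0}/\mathfrak{m}^{r+1}$.
The map $j_r$ comes from a surjection of a free sheaf onto the coherent sheaf of principal parts on $W$.
Hence it extends to a morphism on a proper modification $\tilde{W}\ra W$ that is an isomorphism over the smooth locus.

Suppose $j_r(w)=j_r(w')$ for all $r$. Then the irreducible sets $W-w$ and $W-w'$ have the same formal germ at the origin.
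So they coincide, and $w-w'$ belongs to the finite stabilizer.
Now fix $w$. The germs at $w$ of the fibers of $j_r$ form a descending chain, which becomes stationary.
From then on, the irreducible components through $w$ of these fibers do not change, so they lie in all fibers and reduce to $w$.
Thus for large $r$ the point $w$ is isolated in its fiber, and $j=j_r$ is unramified on a dense Zariski open set of smooth points.

Let $w$ be a point in this open set, and $v\neq0$ a tangent vector to $W$ at $w$. Embed the Grassmannian into a projective space.
There is a linear subspace of codimension $m-1$ through $j(w)$ whose preimage is smooth of dimension one at $w$, with tangent vector $v$.
The irreducible component through $w$ of the preimage in $\tilde{W}$ is a proper rigid curve, and its normalization is a smooth projective curve.
Up to translation, the morphism from this curve to $A$ factors over the Jacobian.
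Identifying tangent spaces by translation, we see that $v$ is tangent to the image of a homomorphism from an abelian variety.

Among all such images, choose $A_0\subset A$ of maximal dimension. It contains all the others, and is itself an abelian variety by GAGA.
Choose $A\ra A'$ whose kernel has identity component $A_0$. The differential of $W\ra A'$ vanishes on a dense Zariski open set.
So this map is constant, and $W$ lies in a translate of $A_0$.
\qed

\begin{proposition}
\label{image}
Let $X$ be a smooth proper connected rigid space whose dualizing sheaf has finite order.
The image of any morphism from $X$ to an abeloid variety $A$ is a translate of an abeloid subvariety.
\end{proposition}

\proof
Passing to a cyclic \'etale covering, we may assume $\omega_X\simeq\O_X$. Let $W$ be the image, and $B$ the identity component of its stabilizer.
Choose a surjection $A\ra A'$ whose kernel has identity component $B$, and let $W'\subset A'$ be the image of $W$.
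The preimage of $W'$ is a finite union of translates of $W$, so $W'$ has finite stabilizer.
We have to show that $W'$ is a point.

Suppose not. By Lemma \ref{algebraic}, it is a subvariety of an abelian variety, and not a translate of an abelian subvariety.
According to \cite{Ueno}, Theorem 10.3, its desingularizations have geometric genus at least two.
In the Stein factorization $X\ra S\ra W'$, the space $S$ is normal and finite over $W'$, hence projective.
Pulling back forms of top degree to a desingularization of $S$, we get $h^0(S_{\rm reg},\omega_S)\geq2$.
This contradicts Proposition \ref{genus}.
\qed

%===========================================================
\section{Wild coverings and the decomposition}
\label{Wild}

We return to the formal lifting $\foY$ with generic fiber $V$, and assume throughout this section that $c_1=0$.
The field $K$ is replaced by finite extensions whenever necessary.

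\begin{lemma}
\label{tame covering}
Let $V'\ra V$ be a Galois covering whose degree $N$ is prime to $p$.
Then $V'$ is the generic fiber of a formal lifting of a smooth connected projective scheme with $c_1=0$.
\end{lemma}

\proof
Let $\Spf(D)\subset\foY$ be a non-empty affine open set. The ring $D$ is regular, $\pi D$ is a prime ideal, and $V'$ gives a finite \'etale
Galois algebra over $D[1/\pi]$. It is tamely ramified along $\pi D$. After adjoining $\pi^{1/N}$ to $R$,
Abhyankar's Lemma and Zariski--Nagata Purity show that the normalization of $D$ in this algebra is \'etale.
These normalizations glue to a finite \'etale $\foY'\ra\foY$ with generic fiber $V'$.
Its closed fiber is finite and \'etale over $Y$, and is connected because $V'$ is.
\qed

\medskip
The next result says that for large $p$, all one-forms on coverings already appear on coverings of this kind.

\begin{proposition}
\label{no wild forms}
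Every covering $V'\ra V$ has $q(V')\leq n$. If $p>2n+1$ and the covering is Galois,
there is an intermediate Galois covering $V''\ra V$ of degree prime to $p$ with $q(V'')=q(V')$.
\end{proposition}

\proof
The normalization of $\foY$ in $V'$ is finite over $\foY$, so $V'$ has projective reduction.
Let $V'\ra A'$ be its Albanese map. By Corollary \ref{isogeny}, the sheaf $\omega_{V'}$ has finite order.
Proposition \ref{image} shows that the image of $V'_\CC$ is an abeloid subvariety.
It is all of $A'_\CC$, because \eqref{first cohomology} is injective. Therefore $q(V')=\dim(A')\leq n$.

Now suppose that $V'\ra V$ is Galois with group $G$, and that $p>2n+1$. The group acts on the vector space $H^1(V'_\CC,\QQ_p)$, of dimension
$$
2q(V')\leq 2n<p-1.
$$
For $e\geq1$, the $p^e$-th cyclotomic polynomial is irreducible over $\QQ_p$ and has degree at least $p-1$.
So all elements of $p$-power order act trivially. They generate a normal subgroup $I\subset G$ of index prime to $p$.
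The quotient $V''=V'/I$ has
$$
H^1(V''_\CC,\QQ_p)=H^1(V'_\CC,\QQ_p)^I=H^1(V'_\CC,\QQ_p),
$$
and consequently $q(V'')=q(V')$.
\qed

\begin{theorem}
\label{decomposition}
Suppose that $c_1=0$ and $p>2n+1$. Then there is a covering $B\times Z\ra V$, where $B$ is an abeloid variety,
$\omega_Z\simeq\O_Z$, and $q(Z')=0$ for every covering $Z'\ra Z$.
\end{theorem}

\proof
By Proposition \ref{no wild forms}, the irregularities of the coverings of $V$ attain a maximum $\tilde{q}$.
The trace map shows that the irregularity does not decrease under coverings, so the maximum is attained on a Galois covering.
By the same proposition, it is attained on a Galois covering $V''\ra V$ of degree prime to $p$.

In light of Lemma \ref{tame covering}, Corollary \ref{isogeny} applies to $V''$. It gives a finite \'etale surjection
$B\times Z_0\ra V''$, where $B$ is an abeloid variety of dimension $\tilde{q}$, and $Z_0$ is smooth and proper
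with dualizing sheaf of finite order. Let $Z$ be a geometrically connected component of a cyclic \'etale covering of $Z_0$
that trivializes this sheaf. For every covering $Z'\ra Z$, the product $B\times Z'$ is a covering of $V$. Hence
$$
\tilde{q}\geq q(B\times Z')=\tilde{q}+q(Z'),
$$
and $q(Z')=0$.
\qed

\begin{corollary}
\label{full}
In Theorem \ref{decomposition}, the factor $Z$ is projective provided $H^2(Z,\O_Z)=0$.
If $\dim(Z)\leq3$, one may choose $Z$ to be a point, a rigid K3 surface, or a projective Calabi--Yau threefold that is geometrically simply-connected.
\end{corollary}

\proof
The space $Z$ is finite over $V$, so it has a proper flat formal model $\foZ$ with an ample sheaf $\shL$ on the closed fiber.
Some power of $\shL$ extends to $\foZ\otimes R/p^2R$. The map $x\mapsto\exp(p^2x)$ gives an exact sequence
$$
\Pic(\foZ)\lra\Pic(\foZ\otimes R/p^2R)\lra H^2(\foZ,\O_\foZ).
$$
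If $H^2(Z,\O_Z)=0$, the group on the right is torsion. Then a further power of $\shL$ extends to $\foZ$,
and $Z$ is projective by Grothendieck's Existence Theorem.

Since $\omega_Z\simeq\O_Z$ and $q(Z)=0$, the space $Z$ is not a curve, and in dimension two it is a K3 surface by definition.
In dimension three, Serre duality gives $h^2(\O_Z)=q(Z)=0$. So $Z$ is projective, and by \cite{Beauville}
it has a covering that is a geometrically simply-connected Calabi--Yau threefold.
\qed

%===========================================================
\section{Non-existence of formal liftings}
\label{Non-existence}

With Theorem \ref{albanese} in place of Cao's theorem, the argument of \cite{RS}, Section 5
carries over to formal liftings. Here $p$ is arbitrary.

\begin{proposition}
\label{obstruction}
Suppose that $Y$ is Albanese-homogeneous. Let $F\subset Y$ be a smooth connected closed subscheme of dimension $n-\dim(\Alb_Y)$
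that is contracted by the Albanese map. If its normal sheaf $\shN$ has $H^1(F,\shN)=0$ and non-trivial determinant,
then $Y$ admits no formal lifting.
\end{proposition}

\proof
Suppose that $\foY$ is a formal lifting, and extend $K$ as in Theorem \ref{albanese}.
The obstructions to extending $F$ lie in $H^1(F,\shN)$, so $F$ is the closed fiber of a smooth closed formal subscheme $\foF\subset\foY$.
By the Rigidity Lemma, $\foF\ra\foA$ is constant. Thus $\foF_K$ lies in a fiber of the smooth morphism $\alpha:V\ra A$.
Both have the same dimension by Proposition \ref{good reduction}, so $\foF_K$ is open in the fiber and has trivial normal sheaf.

In turn, $\det(\shN_{\foF/\foY})$ and its dual have non-zero sections on the generic fiber.
Multiplying them by suitable powers of $\pi$, we obtain sections on $\foF$ that do not vanish identically on $F$.
So both $\det(\shN)$ and its dual have non-zero sections on the integral proper scheme $F$.
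Hence $\det(\shN)$ is trivial, contrary to the assumption.
\qed

\medskip
Recall from \cite{RS} that a Moret-Bailly family is a quotient $Y=(E\times\PP^r)/G$. Here $E$ is a superspecial abelian variety
of dimension $r+1$, and $G\subset E\times\PP^r$ is a family of subgroup schemes of height one with sheaf of Lie algebras $\O_{\PP^r}(-d)$, for some $d\geq1$.

\begin{corollary}
If $r\geq3$, or if $r=2$ and $d\leq2$, the Moret-Bailly family $Y$ admits no formal lifting.
\end{corollary}

\proof
The Albanese variety is $E^{(p)}$ (\cite{RS}, Proposition 4.3), and the translation action of $E$ shows that $Y$ is Albanese-homogeneous.
The zero section $F=\PP^r$ is contracted by the Albanese map and has the required dimension.
By \cite{RS}, Proposition 3.2, its normal sheaf is $\shE_d\oplus\O_{\PP^r}(-pd)$, where $\shE_d$ is the cokernel of
$\O_{\PP^r}(-d)\ra\O_{\PP^r}^{\oplus r+1}$. Under our assumptions the groups $H^1(\PP^r,\O_{\PP^r}(-pd))$ and $H^2(\PP^r,\O_{\PP^r}(-d))$ vanish,
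hence so does $H^1(F,\shN)$. The determinant is $\O_{\PP^r}(d-pd)$, and Proposition \ref{obstruction} applies.
\qed

\medskip
This includes all families with $r\geq2$, $p\geq3$ and anti-nef dualizing sheaf, for which formal non-liftability was conjectured in \cite{RS}.

%===========================================================
\end{document}
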